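\documentclass[12pt]{amsart}

\usepackage{amssymb, booktabs}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\proj}{{\mathbb P}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Dc}{\check{\mathcal{D}}}
\newcommand{\Fn}{\mathcal{F}_{n}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\m}{\mathfrak{m}}

\begin{document}

\title[Rational images of modular varieties]{Rational images of modular varieties and of universal holomorphic symplectic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a rational fibration of a locally symmetric variety of higher rank
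over a non-uniruled base has small fibers, whatever the arithmetic group.
For orthogonal modular varieties the fibers have at most half the dimension.
For the other irreducible domains they have dimension at most $5$, independently of the rank.
Hilbert modular varieties have no such fibration.
All rational images of larger codimension are therefore rationally connected.
We then show that the only additional fibrations of this kind on an
$n$-fold universal family of holomorphic symplectic varieties are the forgetful maps.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Modular forms have long been the main tool for showing that a moduli space is not uniruled.
They were used in this way by
\begin{itemize}
\item Tai \cite{Ta}, Freitag \cite{Fr} and Mumford \cite{Mu} for abelian varieties,
\item Gritsenko-Hulek-Sankaran \cite{GHS} for $K3$ surfaces, and
\item Ma \cite{Ma} for the $n$-fold fiber products $\Fn\to\M$ of universal families of holomorphic symplectic varieties.
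\end{itemize}
These works look for pluricanonical forms on the variety itself.
Birational classification asks for more.
Whether a variety is rationally connected, or special in the sense of Campana,
depends on the bases of all its rational fibrations.
The purpose of this paper is to study these bases, for every modular variety and for $\Fn$.

For an irreducible bounded symmetric domain $\D$ we define an integer $m(\D)$ as follows.
The first six columns concern the domains of rank $\geq 2$.

\begin{center}
\small
\begin{tabular}{cccccccc}
\toprule
$\D$ & ${\rm I}_{r,s}$ & ${\rm II}_{r}$ & ${\rm III}_{g}$ & ${\rm IV}_{b}$ & ${\rm V}$ & ${\rm VI}$ & ball
\\ \midrule
group & ${\rm U}(r,s)$ & ${\rm SO}^{\ast}(2r)$ & ${\rm Sp}(2g)$ & ${\rm O}(2,b)$ & $E_{6}$ & $E_{7}$ & ${\rm U}(1,r)$
\\ \midrule
$\dim \D$ & $rs$ & $\binom{r}{2}$ & $\binom{g+1}{2}$ & $b$ & $16$ & $27$ & $r$
\\ \midrule
$m(\D)$ & $2$ & $3$ & $1$ & $[b/2]$ & $4$ & $5$ & $r-1$
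\\ \bottomrule
\end{tabular}
\end{center}

For a product $\D=\D_{1}\times\cdots\times\D_{k}$ of irreducible domains we put
$m(\D)=0$ if some $\D_{i}$ is the disc, and $m(\D)=\sum_{i}m(\D_{i})$ otherwise.
Our main result is the following.

\begin{theorem}\label{thm:main}
Let $X=\Gamma\backslash\D$ be the quotient of a bounded symmetric domain
by an irreducible arithmetic group, possibly with torsion.
If $X\dashrightarrow Y$ is a dominant rational map and
\begin{equation*}
\dim Y<\dim X-m(\D),
\end{equation*}
then $Y$ is rationally connected.
\end{theorem}

For example, the moduli space of polarized $K3$ surfaces,
in any genus and with any level structure,
dominates only rationally connected varieties in dimension $\leq 9$.
For ${\rm U}(r,s)$ with $r,s\geq 2$, every rational image of codimension $\geq 3$ is rationally connected.
For a Hilbert modular variety, every rational image of smaller dimension is.
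In terms of modular forms, if $\Phi_{0},\dots,\Phi_{l}$ have the same weight,
the algebraic relations among them define a rationally connected subvariety of $\proj^{l}$
as soon as this subvariety has dimension $<\dim X-m(\D)$.
The theorem may be viewed as an analogue, for the function field of $X$, of Margulis' normal subgroup theorem.

The bound is attained for ${\rm III}_{2}={\rm IV}_{3}$ (Remark \ref{rem:Fermat}).
We do not know whether it is optimal for the other irreducible domains of rank $\geq 2$.
For the ball the theorem is empty.

The proof also controls Campana's core, and has the following consequence.

\begin{corollary}\label{cor:special}
If $X$ is covered by rationally connected (resp.~special) subvarieties of dimension $>m(\D)$,
then $X$ is rationally connected (resp.~special).
In particular, $X$ is special when $0\leq\kappa(X)<\dim X-m(\D)$.
\end{corollary}

Now let $\mathcal{F}\to\M$ be a smooth projective family of irreducible holomorphic symplectic manifolds.
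For $I\subset\{1,\dots,n\}$ we write $\Fn\to\mathcal{F}_{I}$ for the projection
to the fiber product of the factors in $I$.

\begin{theorem}\label{thm:family}
Assume that the period map of $\mathcal{F}\to\M$ is generically finite onto its image.
Then every rational fibration of $\Fn$ over a non-uniruled base
either factors through $\M$ or is birational to a projection $\Fn\to\mathcal{F}_{I}$.
Moreover:
\begin{enumerate}
\item If $\M$ is rationally connected, then $\Fn$ is rationally connected whenever it is uniruled.
\item If $\M$ is birational to an orthogonal modular variety of dimension $b\geq 3$,
then every rational image of $\Fn$ of dimension $<b/2$ is rationally connected.
\end{enumerate}
\end{theorem}

Part (1) applies to the six families studied in \cite{Ma}.
Rational images of a single holomorphic symplectic manifold were considered by Lin \cite{Li}.

The closest predecessors of Theorem \ref{thm:main} are the vanishing theorems for holomorphic $p$-forms
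of Hotta-Wallach \cite{HW}, Parthasarathy \cite{Pa} and Weissauer \cite{We}.
They exclude some images $Y$ with $p_{g}(Y)>0$, but say nothing about, for instance, a Godeaux surface.
Moreover, holomorphic forms do exist in degrees far below $\dim X-m(\D)$,
such as degree $g$ for ${\rm III}_{g}$.
Mok's rigidity theory \cite{Mo} treats holomorphic maps to nonpositively curved targets,
whereas our maps have base points and no metric is given on $Y$.
Foliations of codimension $1$ with pseudo-effective conormal bundle are described by Touzet \cite{To}.

Theorem \ref{thm:main} is proved in two steps.
A fibration over a non-uniruled base gives a vector-valued modular form
twisted by the inverse of a pseudo-effective line bundle.
The first step (Theorem \ref{thm:Bochner}) shows that Parthasarathy's inequality survives this twist.
Here we follow the $\partial\bar{\partial}$-method of Siu \cite{Si}
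and the treatment of twisted forms by Demailly \cite{De}.
The second step uses that this modular form is decomposable.
Its vanishing components become differential equations for the fibers,
and these are the equations studied by Bryant \cite{Br} and Hong \cite{Ho}
in connection with the rigidity of Schubert varieties.
A large fiber would then be algebraically degenerate in the compact dual of $\D$,
which its monodromy forbids.

Notation and background are collected in \S\ref{sec:prelim}.
In \S\ref{sec:twisted} we prove the vanishing theorem and reduce Theorem \ref{thm:main}
and Corollary \ref{cor:special} to a bound for each factor of $\D$.
That bound is proved case by case in \S\ref{sec:orth} -- \S\ref{sec:product}.
Theorem \ref{thm:family} is proved in \S\ref{sec:family}.

We work over $\C$.
Birational properties of a variety refer to a smooth projective model.
A \textit{rational fibration} is a dominant rational map with irreducible general fiber.

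\section{Preliminaries}\label{sec:prelim}

In this section we fix notation for fibrations (\S\ref{ssec:fib}) and symmetric domains (\S\ref{ssec:domain}),
and prove a density lemma for modular varieties (\S\ref{ssec:modular}).

\subsection{Pseudo-effective fibrations}\label{ssec:fib}

Let $f\colon V\dashrightarrow Y$ be a dominant rational map of smooth projective varieties with $p=\dim Y>0$.
Let $\N_{f}\subset\Omega_{V}^{1}$ be the saturation of $f^{\ast}\Omega_{Y}^{1}$.
Its determinant $L_{f}\subset\Omega_{V}^{p}$ is a line bundle.
We call $f$ \textit{pseudo-effective} if $L_{f}$ is pseudo-effective.

Passing to the Stein factorization of $f$ does not change $L_{f}$.
If $g\colon V'\dashrightarrow V$ is dominant and generically finite,
pullback of forms gives a nonzero map $g^{\ast}L_{f}\to L_{f\circ g}$ outside codimension $2$, hence everywhere.
So $f\circ g$ is pseudo-effective if $f$ is.
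In particular the notion is birational.
We use the following results.

\begin{enumerate}
\item[(a)] If $Y$ is not uniruled, then $K_{Y}$ is pseudo-effective \cite{BDPP}, and hence so is $f$.
\item[(b)] The base of the maximal rationally connected (MRC) fibration is not uniruled \cite{GrHS}.
\item[(c)] The core $c$ of $V$ is a rational fibration whose base is a point exactly when $V$ is special.
Otherwise $L_{c}$ has Iitaka dimension equal to the dimension of the base, so $c$ is pseudo-effective.
Varieties of Kodaira dimension $0$ are special. See \cite{Ca}.
\end{enumerate}

The MRC fibration (resp.~the core) contracts every rationally connected (resp.~special) subvariety
through a very general point.

\subsection{Hermitian symmetric domains}\label{ssec:domain}

Let $\D=G/K$ be irreducible, with $G$ adjoint, and let $\Dc$ be its compact dual.
Each representation $V$ of $K$ defines a homogeneous Hermitian holomorphic vector bundle on $\D$,
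which we also denote by $V$.
We write $\mathfrak{g}_{\C}=\m\oplus\mathfrak{k}_{\C}\oplus\p$,
where $\m$ gives the tangent bundle and $\p$ the cotangent bundle.
There are open embeddings $\D\subset\m\subset\Dc$.

Choose positive roots $\Delta_{c}\sqcup\Delta_{nc}$ so that $\Delta_{nc}$ is the set of weights of $\p$.
Let $\rho_{c}$, $\rho_{nc}$ be the half sums and $\rho=\rho_{c}+\rho_{nc}$.
There is one noncompact simple root $\alpha_{0}$. It is the lowest weight of $\p$.
We write $V_{\mu}$ for the irreducible $K$-module of highest weight $\mu$.

An \textit{ideal} is a subset $J\subset\Delta_{nc}$ such that
$\gamma\in\Delta_{nc}$, $\alpha\in\Delta_{c}$ and $\gamma+\alpha\in J$ imply $\gamma\in J$.
We put
\begin{equation*}
\mu_{J}=\sum_{\gamma\in\Delta_{nc}\setminus J}\gamma, \qquad
V_{J}=V_{\mu_{J}}, \qquad
\Lambda_{J}=\mu_{J}+\rho_{c}-\rho_{nc}.
\end{equation*}
By Kostant \cite{Ko}, the $V_{J}$ are pairwise non-isomorphic and
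\begin{equation}\label{eqn:Kostant}
\wedge^{\dim\D-q}\,\p=\bigoplus_{|J|=q}V_{J}.
\end{equation}
Moreover $\Delta_{c}\cup(\Delta_{nc}\setminus J)\cup(-J)$ is a positive system with half sum $\Lambda_{J}$.
Thus $|\Lambda_{J}|=|\rho|$, and $\langle\Lambda_{J},\gamma^{\vee}\rangle=-1$
exactly when $-\gamma$ is simple in this system.
If $\gamma$ and $\gamma+\alpha$ are in $J$ with $\alpha\in\Delta_{c}$,
then $-\gamma=-(\gamma+\alpha)+\alpha$ is not simple. Hence
\begin{equation}\label{eqn:nonmaximal}
\langle\Lambda_{J},\gamma^{\vee}\rangle\leq-2
\qquad\textrm{if $\gamma\in J$ is not maximal in $J$}.
\end{equation}

\subsection{Modular varieties}\label{ssec:modular}

From here until \S\ref{sec:product} we let $\D=\D_{1}\times\cdots\times\D_{k}=G/K$
with $G=G_{1}\times\cdots\times G_{k}$ adjoint,
and $\Gamma\subset G$ is a torsion-free irreducible arithmetic group.
Then $X=\Gamma\backslash\D$ is smooth and quasi-projective, and
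$\Omega_{X}^{1}=\Omega_{1}\oplus\cdots\oplus\Omega_{k}$ according to the factors.
Let $\omega$ be the invariant K\"ahler form.
By irreducibility, an element $\neq 1$ of $\Gamma$ has nontrivial image in every $G_{i}$.
If $k\geq 2$, each $G_{i}$ acts ergodically on $\Gamma\backslash G$ by Moore's theorem (see \cite{Zi}).

There are compactly supported smooth functions $0\leq\chi_{R}\leq 1$ on $X$
which converge to $1$ as $R\to\infty$ and whose Hessians converge uniformly to $0$.
Indeed, average the distance from a point of $X$ against a smooth, radial, compactly supported kernel on $\D$.
The result is a proper function $\tau$ with bounded gradient and Hessian,
and we take $\chi_{R}=\chi(\tau/R)$ for a bump function $\chi$.

\begin{lemma}\label{lem:dense}
Let $Z$ be a general fiber of a rational fibration of $X$, with $\dim Z>0$,
and let $\tilde{Z}\subset\D$ be an irreducible component of its inverse image.
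Then every nonempty open subset of $\tilde{Z}$ is Zariski dense in $\Dc$.
\end{lemma}

\begin{proof}
We restrict the fibration to a Zariski open set $X^{\circ}\subset X$
on which it is a smooth morphism and a topological fiber bundle.
Since $\pi_{1}(X^{\circ})\to\Gamma$ is surjective,
the image $H$ of $\pi_{1}(Z)$ is a normal subgroup of $\Gamma$.
If $H$ were trivial, $Z$ would lift to $\D$.
This is impossible, because bounded holomorphic functions on $Z$ are constant.
By Borel's density theorem, the Zariski closure of $H$ is normal in $G_{\C}$.
It has nontrivial image in every simple factor, so it equals $G_{\C}$.
As $H$ preserves $\tilde{Z}$, the Zariski closure of $\tilde{Z}$ is $\Dc$.
The assertion follows by the identity theorem.
\end{proof}

\section{Fibrations and twisted modular forms}\label{sec:twisted}

In this section we attach a twisted modular form to a pseudo-effective fibration
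and prove a vanishing theorem for its components.

Let $f\colon X\dashrightarrow Y$ be a pseudo-effective fibration with $0<p=\dim Y<\dim X$.
For a general point $x$, let $q_{i}$ be the dimension of the image in $T\D_{i}$
of the tangent space at $x$ to the fiber of $f$.
Our goal is the following.

\begin{theorem}\label{thm:factor}
We have $1\leq q_{i}\leq m(\D_{i})$ for every $i$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:special}]
The fibers of $f$ have dimension at most $\sum q_{i}$.
So Theorem \ref{thm:factor} shows that a pseudo-effective fibration over a positive-dimensional base
has fibers of dimension $\leq m(\D)$.
(When a factor is the disc, it shows that $f$ does not exist.)
By \S\ref{ssec:fib} this remains true for arbitrary $\Gamma$,
after passing to a torsion-free subgroup of finite index in $\Gamma\cap G$ and taking the Stein factorization.

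If $Y$ in Theorem \ref{thm:main} is not rationally connected,
we compose with its MRC fibration and obtain a contradiction from (a) and (b).
For Corollary \ref{cor:special} we apply the bound to the MRC fibration and to the core of $X$.
Its last assertion holds because the very general fibers of the Iitaka fibration have Kodaira dimension $0$.
\end{proof}

The inequality $q_{i}\geq 1$ follows from Lemma \ref{lem:dense}.
In the proof of the upper bound we may take $i=1$,
and the notation of \S\ref{ssec:domain} will refer to $\D_{1}$.

Let $\bar{X}$ be a smooth projective compactification of $X$ with simple normal crossing boundary,
and let $L=L_{f}$ on $\bar{X}$.
The inclusion $L\subset\Omega^{p}_{\bar{X}}$ is a section
\begin{equation*}
\theta\in H^{0}(\bar{X},\Omega_{\bar{X}}^{p}\otimes L^{-1}).
\end{equation*}
We fix a singular metric on $L$ with plurisubharmonic local weights $\varphi$.
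The dual metric on $L^{-1}$ is locally $e^{\varphi}$, which is bounded.
Norms of twisted sections are taken with respect to $\omega$ and this metric.

\begin{lemma}\label{lem:L2}
The function $|\theta|^{2}$ is integrable on $X$.
\end{lemma}

\begin{proof}
Up to a positive constant, $|\theta|^{2}\omega^{\dim X}$ equals
$(\sqrt{-1})^{p^{2}}e^{\varphi}\,\theta\wedge\bar{\theta}\wedge\omega^{\dim X-p}$.
In a boundary chart, $e^{\varphi}$ and the coefficients of $\theta$ are bounded.
By the Schwarz lemma, $\omega$ is bounded by a multiple of the Poincar\'e metric
of the punctured polydisc (see \cite{Bo}).
The latter has finite volume near the boundary.
\end{proof}

We say that an ideal $J$ is \textit{forbidden} if there is $\gamma\in\Delta_{nc}$ with
\begin{equation}\label{eqn:forbidden}
V_{\mu_{J}+\gamma}\subset V_{J}\otimes\p
\qquad\textrm{and}\qquad
\langle\Lambda_{J},\gamma^{\vee}\rangle\leq-2.
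\end{equation}

\begin{theorem}\label{thm:Bochner}
Let $J$ be forbidden, and let $V'$ be a homogeneous bundle coming from $\D_{2}\times\cdots\times\D_{k}$.
Then every square-integrable holomorphic section $s$ of $V_{J}\otimes V'\otimes L^{-1}$ over $X$ is zero.
\end{theorem}

\begin{proof}
Put $V=V_{J}$ and $\mu=\mu_{J}$, and let $\gamma$ be as in \eqref{eqn:forbidden}.
Let $\pi$ be the orthogonal projection of $V\otimes\p$ to its $V_{\mu+\gamma}$-isotypic part.
It defines a parallel endomorphism of $V\otimes\Omega_{1}$.
With $z^{a}$ running over coordinates on $\D_{1}$, consider the tensor
\begin{equation*}
P^{a\bar{b}}=\langle\,\pi(s\otimes dz^{a}),\;s\otimes dz^{b}\,\rangle.
\end{equation*}
It is Hermitian semipositive, and $|P|\leq C|s|^{2}$.

We first compute locally, assuming $\varphi$ smooth.
Let $R_{a\bar{b}}=[\nabla_{a},\nabla_{\bar{b}}]$ be the curvature of $V$.
Since $s$ is holomorphic and $V'$ is flat along $\D_{1}$, we have
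$\nabla_{\bar{b}}\nabla_{a}s=\varphi_{a\bar{b}}s-R_{a\bar{b}}s$.
Summing over $a$ and $b$, we find
\begin{equation}\label{eqn:Bochner}
\nabla_{\bar{b}}\nabla_{a}P^{a\bar{b}}
=|\pi(\nabla_{a}s\otimes dz^{a})|^{2}+\varphi_{a\bar{b}}P^{a\bar{b}}
-\langle\pi(R_{a\bar{b}}s\otimes dz^{a}),s\otimes dz^{b}\rangle.
\end{equation}
The first two terms on the right are nonnegative.
The last pairing comes from an invariant form on the irreducible module $V$,
so it equals $c|s|^{2}$ for a constant $c$.

Next we show that $c<0$.
Take the $dz^{a}$ orthonormal at the base point, and define an endomorphism $A$ of $V\otimes\p$ by
$A(v\otimes dz^{b})=\sum_{a}R_{a\bar{b}}v\otimes dz^{a}$.
Taking the trace over $V$ gives $c\dim V={\rm tr}(\pi A)$.
Up to sign, the curvature of a homogeneous bundle is the action of the bracket $\m\times\p\to\mathfrak{k}_{\C}$.
By invariance of the Killing form of $\mathfrak{g}_{\C}$, we therefore have
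\begin{equation*}
A=\lambda\sum_{j}k_{j}\otimes k^{j},
\end{equation*}
where $k_{j}$, $k^{j}$ are dual bases of $\mathfrak{k}_{\C}$ and $\lambda$ is a constant independent of $V$.
The canonical bundle $\det\p$ is positive, so $\lambda>0$.

The Casimir operator of $\mathfrak{k}_{\C}$ acts on $V_{\nu}$ by $(\nu,\nu+2\rho_{c})$.
On $\p$, whose lowest weight $\alpha_{0}$ is simple, it acts by
$(\alpha_{0},\alpha_{0}-2\rho_{c})=2(\rho_{nc},\alpha_{0})=2(\rho_{nc},\gamma)$.
Hence $A$ acts on the image of $\pi$ by
\begin{equation*}
\frac{\lambda}{2}\left(2(\mu+\rho_{c},\gamma)+|\gamma|^{2}-2(\rho_{nc},\gamma)\right)
=\frac{\lambda|\gamma|^{2}}{2}\left(\langle\Lambda_{J},\gamma^{\vee}\rangle+1\right)<0.
\end{equation*}
Since $\pi\neq 0$, this proves $c<0$.

Now \eqref{eqn:Bochner} gives
\begin{equation*}
\nabla_{\bar{b}}\nabla_{a}P^{a\bar{b}}\geq|c|\,|s|^{2}.
\end{equation*}
For singular $\varphi$ this inequality holds in the sense of distributions.
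Indeed, it is local, and locally $\varphi$ is a decreasing limit of smooth plurisubharmonic functions,
for which $P$ and $|s|^{2}$ converge boundedly.
Testing it against $\chi_{R}$, we obtain
\begin{equation*}
|c|\int_{X}\chi_{R}|s|^{2}
\;\leq\;\int_{X}(\chi_{R})_{a\bar{b}}P^{a\bar{b}}
\;\leq\;C\,\sup|\nabla^{2}\chi_{R}|\int_{X}|s|^{2}.
\end{equation*}
Letting $R\to\infty$, we conclude that $s=0$.
\end{proof}

We translate this into a condition on the fibers.
For a $q$-dimensional subspace of the tangent space of $\D_{1}$,
the determinant of its annihilator is a line in \eqref{eqn:Kostant}.
We call it the \textit{conormal line}.

\begin{corollary}\label{cor:fiber}
Assume $q_{1}<\dim\D_{1}$.
Then $\D_{1}$ contains a connected, locally closed complex submanifold $W$ of dimension $q_{1}$ such that
\begin{enumerate}
\item the conormal lines of $W$ have no component in any $V_{J}$ with $J$ forbidden;
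\item every nonempty open subset of $W$ is Zariski dense in $\Dc_{1}$.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $W$ be the image in $\D_{1}$ of a small neighborhood of a general point of a general fiber.
Then (2) follows from Lemma \ref{lem:dense}.
The conormal space of $W$ is $\N_{f}\cap\Omega_{1}$.
Thus the component of $\theta$ of degree $\dim\D_{1}-q_{1}$ in $\Omega_{1}$
is pointwise a product $\eta\otimes\eta'$, where $\eta$ spans the conormal line of $W$ and $\eta'\neq 0$.
The decomposition \eqref{eqn:Kostant} is holomorphic and orthogonal,
so (1) follows from Lemma \ref{lem:L2} and Theorem \ref{thm:Bochner}.
\end{proof}

In \S\ref{sec:orth} and \S\ref{sec:other} we assume $q_{1}<\dim\D_{1}$ and prove $q_{1}\leq m(\D_{1})$.
There is nothing to prove for the ball.
The assumption is automatic when $k=1$, and is verified in \S\ref{sec:product} when $k\geq 2$.

\section{Orthogonal modular varieties}\label{sec:orth}

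In this section we prove Theorem \ref{thm:factor} for $\D_{1}={\rm IV}_{b}$ with $b\geq 3$.
We use the standard weights $e_{0}$ for ${\rm SO}(2)$ and $e_{1},\dots,e_{[b/2]}$ for ${\rm SO}(b)$.
Then $\Delta_{nc}$ consists of the $e_{0}\pm e_{j}$, together with $e_{0}$ when $b$ is odd, and
\begin{equation*}
\rho_{nc}=\frac{b}{2}e_{0}, \qquad \rho_{c}=\sum_{j\geq 1}\left(\frac{b}{2}-j\right)e_{j}.
\end{equation*}

\begin{lemma}\label{lem:orth}
For $0<l<b/2$ we have $\wedge^{l}\p=V_{J}$ with $J$ forbidden.
\end{lemma}

\begin{proof}
The module $\wedge^{l}\p$ is irreducible, of highest weight $\mu=le_{0}+e_{1}+\cdots+e_{l}$.
Contraction with the quadratic form shows that $\wedge^{l}\p\otimes\p$
contains $V_{\mu+\gamma}$ for $\gamma=e_{0}-e_{l}$. Finally,
\begin{equation*}
\langle\mu+\rho_{c}-\rho_{nc},\gamma^{\vee}\rangle
=\left(l-\frac{b}{2}\right)-\left(1+\frac{b}{2}-l\right)=2l-b-1\leq-2. \qedhere
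\end{equation*}
\end{proof}

By Corollary \ref{cor:fiber} (1), it follows that $b-q_{1}\geq b/2$.
Thus $q_{1}\leq[b/2]$, as required.

\begin{remark}\label{rem:Fermat}
The bound is attained for $b=3$, that is, for Siegel modular threefolds.
Let $x_{1},\dots,x_{6}$ be the branch points of a curve of genus $2$.
Consider the four even theta constants attached to the triples $\{1,2,j\}$ with $3\leq j\leq 6$.
By Thomae's formula, their fourth powers are, up to signs and a common factor, the residues of
\begin{equation*}
\frac{(x-x_{1})(x-x_{2})\,dx}{(x-x_{3})\cdots(x-x_{6})}.
\end{equation*}
The only relation among these residues is that their sum is zero.
So the four theta constants map the Siegel modular threefold of level $\Gamma(4,8)$
dominantly to the Fermat quartic surface.
\end{remark}

\section{The other irreducible domains}\label{sec:other}

In this section we prove Theorem \ref{thm:factor} when $\D_{1}$ has rank $\geq 2$ and is of type I, II, III, V or VI.
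The Dynkin diagram is then simply laced or of type $C$.

Let $\Sigma$ be a connected subdiagram containing $\alpha_{0}$.
The roots of $\Delta_{nc}$ supported on $\Sigma$ form an ideal $J_{\Sigma}$.
Its unique maximal element is the highest root $\beta_{\Sigma}$ of $\Sigma$.
The corresponding Schubert variety $S_{\Sigma}\subset\Dc_{1}$ is smooth of dimension $|J_{\Sigma}|$,
and its conormal lines lie in $V_{J_{\Sigma}}$.
We call $\Sigma$ \textit{linear} if it is of type $A_{q}$ with $\alpha_{0}$ at one end.
Then $|J_{\Sigma}|=q$ and $S_{\Sigma}\simeq\proj^{q}$.

The numbers $m=m(\D_{1})$ come from the diagram.
In type III the only linear subdiagram is $\{\alpha_{0}\}$.
In the other types, a path starting at $\alpha_{0}$ meets exactly one node where it can be continued in two ways.
This is its $(m-1)$-th node, namely the first, second, third and fourth in type I, II, V and VI respectively.

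\subsection{Forbidden ideals}

The next lemma is a first order version of the classification in \cite{Pa}.
We give a direct proof.

\begin{lemma}\label{lem:Levi}
A nonempty ideal $J$ which is not of the form $J_{\Sigma}$ is forbidden.
\end{lemma}

\begin{proof}
Write $\mu=\mu_{J}$.
By \eqref{eqn:nonmaximal}, it suffices to find a non-maximal $\gamma\in J$ with $V_{\mu+\gamma}\subset V_{J}\otimes\p$.

Let $\alpha$ be a compact simple root.
The complement of $J$ meets each $\alpha$-string of $\Delta_{nc}$ in an upper segment.
So each string contributes a nonnegative amount to $\langle\mu,\alpha^{\vee}\rangle$,
and contributes zero only if it lies in $J$ or is disjoint from $J$.
Let $\Sigma$ be the connected component of $\alpha_{0}$ in the subdiagram
formed by $\alpha_{0}$ and the compact simple roots orthogonal to $\mu$.
Then $J$ is a union of $\alpha$-strings for every compact $\alpha\in\Sigma$.
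In particular $J\supset J_{\Sigma}$.
A minimal element of $J\setminus J_{\Sigma}$ has the form $\gamma'+\alpha'$,
with $\gamma'\in J_{\Sigma}$ and $\alpha'$ a simple root outside $\Sigma$ and adjacent to it.

Assume first that the diagram is simply laced, and put $\beta=\beta_{\Sigma}$.
We can pass from $\gamma'$ to $\beta$ through roots $\gamma''$, by adding compact simple roots of $\Sigma$ one at a time.
At each step $(\gamma'',\alpha')\leq(\gamma',\alpha')<0$, so $\gamma''+\alpha'$ is a root.
By the string property it stays in $J$.
Hence $\beta+\alpha'\in J$, and $\beta$ is not maximal.
The weight $\mu+\beta$ is dominant for $K$.
Indeed, $\langle\beta,\alpha^{\vee}\rangle\geq 0$ for simple $\alpha$,
unless $\alpha$ is outside $\Sigma$ and adjacent to it.
In that case $\langle\beta,\alpha^{\vee}\rangle=-1$ and $\langle\mu,\alpha^{\vee}\rangle\geq 1$.
Since $\p$ is minuscule, $V_{\mu+\beta}$ occurs in $V_{J}\otimes\p$.

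In type $C_{g}$ we have $\p={\rm Sym}^{2}\C^{g}$, $\alpha_{0}=2e_{g}$ and $\mu=(\mu_{1},\dots,\mu_{g})$.
Let $t$ be the first index with $\mu_{t}=\mu_{g}$.
Then $\beta_{\Sigma}=2e_{t}$ and $\gamma'+\alpha'=e_{t-1}+e_{g}$.
By the string property, $e_{t-1}+e_{t}\in J$.
If $\mu_{t-1}-\mu_{t}\geq 2$, Pieri's rule allows us to take $\gamma=2e_{t}$.
Suppose that $\mu_{t-1}-\mu_{t}=1$.
The string $2e_{t},\,e_{t-1}+e_{t},\,2e_{t-1}$ must lie in $J$,
since otherwise it would contribute $2$ to $\mu_{t-1}-\mu_{t}$.
Let $u$ be the first index with $\mu_{u}=\mu_{t-1}$.
By the string property again, $2e_{u}\in J$.
Thus $\gamma=e_{u}+e_{t}$ is a non-maximal element of $J$,
and $V_{\mu+\gamma}$ occurs by Pieri's rule.
\end{proof}

\begin{lemma}\label{lem:pure}
Let $q>m$, and let $\eta\neq 0$ be a decomposable element of $\bigoplus_{|J_{\Sigma}|=q}V_{J_{\Sigma}}$.
Then $\eta$ lies in a single summand.
\end{lemma}

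\begin{proof}
Put $J_{\Sigma}^{-}=J_{\Sigma}\setminus\{\beta_{\Sigma}\}$.
We first check that
\begin{equation}\label{eqn:Pieri}
\p\wedge V_{J_{\Sigma}}\subset V_{J_{\Sigma}^{-}}.
\end{equation}
A constituent $V_{J'}$ of the left side has $\Lambda_{J'}=\Lambda_{J_{\Sigma}}+\gamma$ for some $\gamma\in\Delta_{nc}$.
Both weights have length $|\rho|$, so $\langle\Lambda_{J_{\Sigma}},\gamma^{\vee}\rangle=-1$.
Hence $\gamma$ lies in $J_{\Sigma}$ and is maximal there by \eqref{eqn:nonmaximal}.
So $\gamma=\beta_{\Sigma}$, which gives \eqref{eqn:Pieri}.

Next we check that the ideals $J_{\Sigma}^{-}$ with $|J_{\Sigma}|=q$ are distinct.
Suppose that $J_{\Sigma}^{-}=J_{\Sigma'}^{-}$.
If $\Sigma$ is not linear, the supports of the roots in $J_{\Sigma}^{-}$ cover $\Sigma$.
(In type $A$, remove either end node from $\beta_{\Sigma}$.
In the other types, take the sum of the simple roots of $\Sigma$.)
Then $\Sigma\subset\Sigma'$, and so $\Sigma=\Sigma'$ because $|J_{\Sigma}|=|J_{\Sigma'}|$.
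The same holds if $\Sigma'$ is not linear.
If both are linear, they share their first $q-1$ nodes.
Since $q\neq m$, they share the last node too.

Now write $\eta=\sum\eta_{\Sigma}$, and let $N\subset\p$ be the subspace with $\det N=\C\eta$.
For $\xi\in N$ we have $\sum\xi\wedge\eta_{\Sigma}=0$, and the terms lie in different summands.
Hence $\xi\wedge\eta_{\Sigma}=0$ for all $\xi\in N$ and all $\Sigma$.
This means that each $\eta_{\Sigma}$ is a multiple of $\eta$.
\end{proof}

\subsection{Rigidity of the fibers}

We use the following theorem.
Its classical cases go back to Walters and Bryant (see \cite{Br}).

\begin{theorem}[Hong \cite{Ho}, Main Theorem; see also \cite{RT} \S 1.2]\label{thm:Hong}
Consider an irreducible compact Hermitian symmetric space other than an odd-dimensional quadric.
Let $\Sigma$ be a proper connected subdiagram containing $\alpha_{0}$.
Assume that $\Sigma$ is not linear,
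or that the diagram is simply laced and $\Sigma$ is a maximal linear subdiagram.
Then a connected complex submanifold whose conormal lines all lie in $V_{J_{\Sigma}}$
is an open subset of a translate of $S_{\Sigma}$.
\end{theorem}

This is the rigidity of the Schur differential system of $S_{\Sigma}$.
It is a local statement, and the submanifold need not be closed.

\begin{proposition}\label{prop:other}
We have $q_{1}\leq m$.
\end{proposition}

\begin{proof}
Suppose that $q=q_{1}>m$, and let $W$ be as in Corollary \ref{cor:fiber}.
By Lemmas \ref{lem:Levi} and \ref{lem:pure},
the conormal lines of $W$ lie in one bundle $V_{J_{\Sigma}}$.
The subdiagram $\Sigma$ is proper, because $q<\dim\D_{1}$.
If $\Sigma$ is not linear, Theorem \ref{thm:Hong} shows that $W$ lies in a translate of $S_{\Sigma}$.
This contradicts Corollary \ref{cor:fiber} (2).

So $\Sigma$ is linear, and the diagram is simply laced.
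Let $\alpha$ be the neighbor of the $(m-1)$-th node of $\Sigma$ which is not in $\Sigma$,
and put $\Sigma'=\Sigma\cup\{\alpha\}$.
Then $\Sigma$ is a maximal linear subdiagram of $\Sigma'$.
Let $\m'\subset\m$ be the sum of the root spaces for $-J_{\Sigma'}$.
It is the open cell of the compact Hermitian symmetric space $S_{\Sigma'}$.
Let ${\rm pr}\colon\m\to\m'$ be the projection along the other root spaces.

We regard $W$ as a submanifold of $\m$, where the subbundles $V_{J}$ are invariant under translation.
The condition on $W$ says that $\wedge^{q}T_{w}W\subset E$ for all $w\in W$,
where $E\subset\wedge^{q}\m$ is the irreducible submodule with highest weight vector
$v=\bigwedge_{\gamma\in J_{\Sigma}}v_{-\gamma}$.
Here $v_{-\gamma}$ denotes a root vector.
Let $h$ be the element of the Cartan subalgebra on which the simple roots in $\Sigma'$ vanish
and the other simple roots take the value $1$.
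Then $\wedge^{q}{\rm pr}$ is the projection to the kernel of $h$, and $0$ is the largest eigenvalue of $h$.
This top eigenspace in $E$ is the irreducible module $E'$ generated by $v$ under the centralizer of $h$ in $K_{\C}$.
Thus $\wedge^{q}{\rm pr}$ maps $E$ onto $E'$,
and $E'$ is the module attached to $\Sigma$ for the space $S_{\Sigma'}$.

Fix $w\in W$.
Since $E$ is irreducible, there is $g\in K_{\C}$ such that ${\rm pr}\circ g$ is injective on $T_{w}W$.
Then ${\rm pr}\circ g$ maps a neighborhood of $w$ in $W$ onto a submanifold of $\m'$
which satisfies the hypothesis of Theorem \ref{thm:Hong} in $S_{\Sigma'}$.
That submanifold lies in a proper algebraic subset of $\m'$.
So a neighborhood of $w$ in $W$ lies in a proper algebraic subset of $\m$.
This again contradicts Corollary \ref{cor:fiber} (2).
\end{proof}

\section{Products of domains}\label{sec:product}

In this section we assume $k\geq 2$ and show that $q_{1}<\dim\D_{1}$.
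This finishes the proof of Theorem \ref{thm:factor},
and in particular treats Hilbert modular varieties.
By a \textit{$\D_{i}$-slice} we mean a subset of $\D$ obtained by fixing all coordinates but the $i$-th.

\begin{lemma}\label{lem:constant}
An integrable function $\psi\geq 0$ on $X$ which is plurisubharmonic on every $\D_{i}$-slice
is constant almost everywhere.
\end{lemma}

\begin{proof}
Let $M\psi(x)$ be the mean of $\psi$ over the unit metric ball around $x$ in its slice.
This ball and its measure are invariant under the circle action centered at $x$, so $\psi\leq M\psi$.
On $\Gamma\backslash G$, the operator $M$ is an average of right translations by elements of $G_{i}$.
It therefore preserves integrals, and $\psi=M\psi$ almost everywhere.
The same applies to $\max(\psi,c)$ for every rational number $c$.
Taking $c$ just above $\psi(x)$, we see that for almost all $x$
the function $\psi$ is at most $\psi(x)$ almost everywhere on the ball.
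Since its mean is $\psi(x)$, it equals $\psi(x)$ almost everywhere there.
So $\psi$ is $G_{i}$-invariant on $\Gamma\backslash G$, and Moore's theorem applies.
\end{proof}

\begin{proposition}
The general fiber of $f$ does not submerse onto $\D_{1}$.
\end{proposition}

\begin{proof}
Suppose that it does, that is, $\N_{f}\cap\Omega_{1}=0$.
Put $\Omega'=\bigoplus_{j\geq 2}\Omega_{j}$.
The component $\theta'$ of $\theta$ in $\wedge^{p}\Omega'\otimes L^{-1}$ is then nonzero and decomposable.
The Hermitian bundle $\Omega'$ is trivial on each $\D_{1}$-slice,
so $|\theta'|^{2}$ is plurisubharmonic on these slices.
By Lemmas \ref{lem:L2} and \ref{lem:constant}, it is a positive constant almost everywhere.
As $e^{\varphi}$ is locally bounded, $\theta'$ has no zeros on $X$, and $\varphi$ is smooth there.

Let $h_{1},\dots,h_{l}$ be the coefficients of $\theta'$ on a slice, in a constant unitary frame.
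Then $\log\sum|h_{a}|^{2}+\varphi$ is constant, and both terms are plurisubharmonic.
Hence the first term is pluriharmonic, and $[h_{1}:\cdots:h_{l}]$ is constant on the slice.
Therefore the line spanned by $\theta'$,
viewed as a $K$-equivariant map from $\Gamma\backslash G$ to a projective space, is $G_{1}$-invariant.
By Moore's theorem this map is constant, so the line is $K$-stable.
The $\Omega_{j}$ come from pairwise non-isomorphic irreducible $K$-modules.
It follows that the line is $\det(\bigoplus_{j\in I}\Omega_{j})$
for some nonempty $I\subset\{2,\dots,k\}$.

Consequently $\N_{f}$ is the graph of a holomorphic map
\begin{equation*}
\sigma=(\sigma_{j})\colon\bigoplus_{j\in I}\Omega_{j}\to\Omega_{1}
\end{equation*}
over $X$.
Since $|\sigma|^{2}\leq C|\theta|^{2}/|\theta'|^{2}$, the map $\sigma$ is square-integrable.
On a $\D_{j}$-slice, $\sigma_{j}$ is a tuple of holomorphic vector fields.
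The bisectional curvature of $\D_{j}$ is nonpositive and its Ricci curvature is negative.
So $|\sigma_{j}|^{2}$ is plurisubharmonic on the slice,
and its Laplacian there is at least a positive multiple of $|\sigma_{j}|^{2}$.
By Lemma \ref{lem:constant} it is constant, hence zero.
Thus $\N_{f}=\bigoplus_{j\in I}\Omega_{j}$, and $q_{j}=0$ for $j\in I$.
This contradicts Lemma \ref{lem:dense}.
\end{proof}

The proofs of Theorem \ref{thm:factor}, Theorem \ref{thm:main} and Corollary \ref{cor:special} are now complete.

\section{Universal holomorphic symplectic varieties}\label{sec:family}

In this section we prove Theorem \ref{thm:family}.
We may assume that $\M$ is smooth.
For a very general point $x\in\M$, let $S=\mathcal{F}_{x}$, and let $Z=S^{n}$ be the fiber of $\Fn$,
with projections $p_{i}\colon Z\to S$.
We have the exact sequence
\begin{equation}\label{eqn:cotangent}
0\to T_{x}^{\vee}\M\otimes\mathcal{O}_{Z}\to\Omega^{1}_{\Fn}|_{Z}
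\to\bigoplus_{i=1}^{n}p_{i}^{\ast}\Omega_{S}^{1}\to 0.
\end{equation}
Each component of its extension class is the Kodaira-Spencer map $T_{x}\M\to H^{1}(T_{S})$,
which is injective by our assumption on the period map.

We compute degrees with respect to a product polarization on $Z$.
The Ricci-flat metric of $S$ has irreducible holonomy,
so the bundles $p_{i}^{\ast}\Omega_{S}^{1}$ are stable of degree $0$.
They are pairwise non-isomorphic.
Thus both ends of \eqref{eqn:cotangent} are polystable of degree $0$.
A subsheaf of such a bundle has degree $\leq 0$,
and in case of equality it agrees with a direct summand outside codimension $2$.

\begin{proof}[Proof of Theorem \ref{thm:family}]
Let $f\colon\Fn\dashrightarrow Y$ be a rational fibration with $Y$ not uniruled and $\dim Y>0$.
Put $\N=\N_{f}|_{Z}$.
Since $L_{f}$ is pseudo-effective and $Z$ is very general, we have $\deg\N\geq 0$.
Let $\N'$ be the intersection of $\N$ with the left term of \eqref{eqn:cotangent},
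and $\N''$ its image in the right term.
Both must have degree $0$.
Outside codimension $2$ we therefore have
\begin{equation*}
\N'=U\otimes\mathcal{O}_{Z}, \qquad \N''=\bigoplus_{i\in I}p_{i}^{\ast}\Omega_{S}^{1}
\end{equation*}
for a subspace $U\subset T_{x}^{\vee}\M$ and a subset $I\subset\{1,\dots,n\}$.
The set $I$ does not depend on the very general point $x$.

If $I$ is empty, $f$ is constant on $Z$ and factors through $\M$.
Assume that $I$ is nonempty.
Divide \eqref{eqn:cotangent} by $U\otimes\mathcal{O}_{Z}$ and restrict it to the summands in $I$.
The resulting extension is split by $\N/\N'$ outside codimension $2$, hence everywhere.
So the Kodaira-Spencer map vanishes on the annihilator of $U$, which forces $U=T_{x}^{\vee}\M$.
Thus $f$ and the projection $\Fn\to\mathcal{F}_{I}$ have the same conormal sheaf.
Both have irreducible general fiber, so they are birationally equivalent.

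For (1), suppose that $\Fn$ is uniruled, and let $f$ be its MRC fibration.
The fibers of $f$ are rationally connected of positive dimension,
so $f$ is not one of the projections $\Fn\to\mathcal{F}_{I}$.
Hence $\M$ dominates the base of $f$.
This base is then rationally connected and not uniruled, so it is a point.

For (2), suppose that some rational image of $\Fn$ of dimension $<b/2$ is not rationally connected.
Composing with its MRC fibration and taking the Stein factorization,
we obtain a rational fibration $\Fn\dashrightarrow Y$ with $Y$ not uniruled and $0<\dim Y<b/2$.
Since $\dim Y<\dim\M$, it factors through $\M$.
This contradicts Theorem \ref{thm:main}.
\end{proof}

\begin{thebibliography}{BDPP}

\bibitem[Bo]{Bo} A.~Borel,
\textit{Some metric properties of arithmetic quotients of symmetric spaces and an extension theorem.}
J. Differential Geom. \textbf{6} (1972), 543--560.

\bibitem[BDPP]{BDPP} S.~Boucksom, J.-P.~Demailly, M.~P\u{a}un, T.~Peternell,
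\textit{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension.}
J. Algebraic Geom. \textbf{22} (2013), 201--248.

\bibitem[Br]{Br} R.~Bryant,
\textit{Rigidity and quasi-rigidity of extremal cycles in Hermitian symmetric spaces.}
arXiv:math/0006186.

\bibitem[Ca]{Ca} F.~Campana,
\textit{Orbifolds, special varieties and classification theory.}
Ann. Inst. Fourier \textbf{54} (2004), 499--630.

\bibitem[De]{De} J.-P.~Demailly,
\textit{On the Frobenius integrability of certain holomorphic $p$-forms.}
Complex geometry (G\"ottingen, 2000), 93--98, Springer, 2002.

\bibitem[Fr]{Fr} E.~Freitag,
\textit{Siegelsche Modulfunktionen.} Springer, 1983.

\bibitem[GrHS]{GrHS} T.~Graber, J.~Harris, J.~Starr,
\textit{Families of rationally connected varieties.}
J. Amer. Math. Soc. \textbf{16} (2003), 57--67.

\bibitem[GHS]{GHS} V.~Gritsenko, K.~Hulek, G.~K.~Sankaran,
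\textit{The Kodaira dimension of the moduli of $K3$ surfaces.}
Invent. Math. \textbf{169} (2007), 519--567.

\bibitem[Ho]{Ho} J.~Hong,
\textit{Rigidity of smooth Schubert varieties in Hermitian symmetric spaces.}
Trans. Amer. Math. Soc. \textbf{359} (2007), 2361--2381.

\bibitem[HW]{HW} R.~Hotta, N.~Wallach,
\textit{On Matsushima's formula for the Betti numbers of a locally symmetric space.}
Osaka J. Math. \textbf{12} (1975), 419--431.

\bibitem[Ko]{Ko} B.~Kostant,
\textit{Lie algebra cohomology and the generalized Borel-Weil theorem.}
Ann. of Math. \textbf{74} (1961), 329--387.

\bibitem[Li]{Li} H.-Y.~Lin,
\textit{Rational maps from punctual Hilbert schemes of $K3$ surfaces.} Preprint, 2013.

\bibitem[Ma]{Ma} S.~Ma,
\textit{Kodaira dimension of universal holomorphic symplectic varieties.} arXiv preprint, 2020.

\bibitem[Mo]{Mo} N.~Mok,
\textit{Metric rigidity theorems on Hermitian locally symmetric manifolds.} World Scientific, 1989.

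\bibitem[Mu]{Mu} D.~Mumford,
\textit{On the Kodaira dimension of the Siegel modular variety.}
Lecture Notes in Math. \textbf{997} (1983), 348--375.

\bibitem[Pa]{Pa} R.~Parthasarathy,
\textit{Criteria for the unitarizability of some highest weight modules.}
Proc. Indian Acad. Sci. \textbf{89} (1980), 1--24.

\bibitem[RT]{RT} C.~Robles, D.~The,
\textit{Rigid Schubert varieties in compact Hermitian symmetric spaces.} arXiv:1102.1966.

\bibitem[Si]{Si} Y.-T.~Siu,
\textit{Complex-analyticity of harmonic maps, vanishing and Lefschetz theorems.}
J. Differential Geom. \textbf{17} (1982), 55--138.

\bibitem[Ta]{Ta} Y.-S.~Tai,
\textit{On the Kodaira dimension of the moduli space of abelian varieties.}
Invent. Math. \textbf{68} (1982), 425--439.

\bibitem[To]{To} F.~Touzet,
\textit{On the structure of codimension $1$ foliations with pseudoeffective conormal bundle.} arXiv:1404.6985.

\bibitem[We]{We} R.~Weissauer,
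\textit{Vektorwertige Siegelsche Modulformen kleinen Gewichtes.}
J. Reine Angew. Math. \textbf{343} (1983), 184--202.

\bibitem[Zi]{Zi} R.~Zimmer,
\textit{Ergodic theory and semisimple groups.} Birkh\"auser, 1984.

\end{thebibliography}

\end{document}
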